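# Mostow rigidity for hyperbolic manifolds with Fuchsian ends in high dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $W$ be a compact connected hyperbolic $n$-manifold with nonempty totally geodesic boundary. It is the convex core of a complete infinite-volume manifold $X$, said to have *Fuchsian ends*. Kerckhoff and Storm [KS1] proved that $W$ is infinitesimally rigid for $n\ge4$. They closed by asking whether Mostow rigidity holds: is every homotopy equivalence from $X$ to a complete hyperbolic $n$-manifold homotopic to an isometry? We prove this in all sufficiently high dimensions.

**Theorem 1.** *There is an absolute constant $n_0$ such that, for every $n\ge n_0$ and every $W$ as above, every discrete faithful representation $\rho:\pi_1W\to\operatorname{Isom}(\mathbb H^n)$ is conjugate to the holonomy of $W$. Equivalently, every homotopy equivalence from $X$ to a complete hyperbolic $n$-manifold is homotopic to an isometry.*

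No geometric finiteness is assumed of $\rho$, and no collar condition is imposed on $W$. The constant $n_0$ is effective but very large. The question remains open for $4\le n<n_0$.

A short separate argument proves both conjectures on cusped manifolds from the last section of [KS1].

**Theorem 2.** *Let $W$ be a complete finite-volume hyperbolic $n$-manifold with totally geodesic boundary $M$. If $n\ge5$, then $H^1(W;\mathfrak{so}(n,1))=0$. If $n=4$, every nonzero class has nonzero image in both summands of $H^1(M;\mathfrak{so}(3,1))\oplus H^1(M;\mathbb R^{3,1})$.*

**Previous results.** To my knowledge, the local theorem of [KS1] was the strongest rigidity result valid for all $W$ without further hypotheses on the second structure. It followed reflection-group examples of Kapovich (see [KS1]) and Aougab–Storm [AS]. It allows cusps away from the boundary, and fails for $n=4$ when the boundary has cusps [KS2].

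Global rigidity was known when *both* manifolds have geodesic boundary (Frigerio [Fr]; see also Bonk–Kleiner–Merenkov [BKM]). Storm [St] proved that $W$ minimizes convex core volume. Miller [Mi] recently proved superrigidity for representations admitting an equivariant measurable map on a space of geodesic planes.

**Method.** To a measurable $\rho$-equivariant boundary map we attach a defect function, which measures how far the map is from a Möbius transformation as seen from each point. We prove two estimates.

* **A.** The map can be replaced by one whose defect near $\partial W$ is a tiny fraction of the old total defect.
* **B.** The total defect is controlled by the defect near $\partial W$.

In high dimensions the gain in A beats the loss in B, so iteration drives the defect to zero.

Estimate B composes two barycentre maps in the sense of Douady–Earle [DE] and Besson–Courtois–Gallot [BCG]. The main difficulty is that nothing is known about the ends of the second manifold. We cut it open where $\partial W$ is mapped almost isometrically, and attach model ends there.

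## 2. Setting

Let $H=\mathbb H^n$, $S=\partial H$, $G=\operatorname{Isom}H$ and $m=n-1$. The group $\Gamma=\pi_1W$ acts on $H$ by the holonomy, and by $\rho$ on a second copy $H'$ with boundary $S'$. Both actions are free and properly discontinuous.

We may assume both actions preserve orientation. Indeed, if $\rho$ is the identity on a finite-index normal subgroup, then each $\gamma^{-1}\rho(\gamma)$ centralizes that subgroup. It therefore fixes the limit set pointwise and is trivial.

Until §9, $W\subset H$ denotes the universal cover and $M=\partial W$. **Integrals and volumes of invariant objects are always taken on the quotient by $\Gamma$.**

The dimension $n$ is large, and $C,c>0$ denote absolute constants. Put
$$\tau=e^{-n^{3/5}},\qquad \ell=n^{-1/2},\qquad R=\tfrac12n^{-2/5},\qquad \delta=4n^{-1/3},\qquad [t]=\max(0,\min(1,t)).$$
We use the following conventions, all uniform in $W$ and $\rho$.

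* $A\lesssim B$ means $A\le e^{Cn^{3/5}}B$.
* $\varepsilon$ denotes $e^{-cn^{2/3}}$, where $c$ may decrease from line to line. Thus $\varepsilon$ absorbs the factors hidden in $\lesssim$.
* *Negligible* means $O(e^{-cn^{3/5}})$, and $o(1)$ refers to $n\to\infty$.

Let $\nu_x$ be the visual probability measure at $x$, and $v_x(\xi)$ the unit vector pointing to $\xi\in S$. For $v=v_x(\xi)$ and $v'=v_x(\xi')$, put $f=f_x(\xi,\xi')=\frac12|v-v'|^2$. With $\xi,\xi'$ fixed,
$$\nabla_wv=-w+\langle w,v\rangle v,\qquad \nabla\log\frac{d\nu_x}{d\nu_o}(\xi)=mv,\qquad \nabla f=f\,(v+v').\tag{1}$$

The components of $M$ are hyperplanes $P_j$, the *walls*. Let $h_j$ be the signed distance to $P_j$, positive on the side of $W$. Define
$$r=100\min_jh_j,\qquad W^+=\{\min_j h_j\ge-\delta\}.$$
Let $O_j\subset S$ be the open ball cut off by $P_j$. The union of these balls has full measure. The nearest-point projection $x\mapsto\bar x\in W$ extends to it.

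For $j\ne k$,
$$\cosh h_j\cosh h_k\,\langle\nabla h_j,\nabla h_k\rangle=\sinh h_j\sinh h_k-\cosh d(P_j,P_k).\tag{2}$$
If $0\le h_j,h_k\le\frac12$, this gives $\langle\nabla h_j,\nabla h_k\rangle<-\frac12$. Three unit vectors cannot satisfy this pairwise. Hence **at each point, at most two of the $h_j$ are $\le\frac12$**. For points outside $W$, first project to $W$.

Let $A_t$ denote averaging over spheres of radius $t$.

**Lemma 1.** *For each integer $1\le i\le40$ there is a smooth invariant function $\omega=\omega_i:H\to(0,3]$ such that*
$$\omega\ge1\text{ on }\{r\le i\},\quad \omega\le\varepsilon\text{ on }\{r\ge i+1\},\quad |\nabla\omega|\le n^{2/3}\omega,\quad \Delta\omega\le\omega,\quad A_t\omega\le e^t\omega .$$

*Proof.* Put $\lambda=n^{2/3}$. Fix a smooth convex function $\varphi$ vanishing exactly on $(-\infty,i/100]$, with $0\le\varphi'\le1$. Then
$$\Delta e^{-\lambda\varphi(h_j)}=e^{-\lambda\varphi}\big(\lambda^2\varphi'^2-\lambda\varphi''-m\lambda\varphi'\tanh h_j\big)\le0 .$$
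Cut this function off between $h_j=(i+\frac12)/100$ and $h_j=(i+1)/100$, and sum over $j$. Add a constant $Cn^2e^{-c\lambda}$ to absorb the cutoff errors.

The last inequality follows by radial comparison with $\cosh d(x,\cdot)$, which satisfies $\Delta u=nu$. ∎

Since $A_t$ is self-adjoint, every invariant nonnegative function or measure $\varphi$ satisfies
$$\int_{r\le i}A_t\varphi\le e^t\Big(3\int_{r\le i+1}\varphi+\varepsilon\int\varphi\Big).\tag{3}$$

A *segment* from $x$ means a unit-speed geodesic $x_t$, $0\le t\le4$, with $x_0=x$. Call it *typical* if $r(x_t)\ge\min(r(x)-1,30)$ for all $t$ and $r(x_4)\ge30$.

**Lemma 2.** *If $r(x)\ge3$, a uniformly random segment from $x$ is typical with probability $1-o(1)$.*

*Proof.* For the at most two walls within $\frac12$ of $x$, use
$$\sinh h_j(x_t)=\cosh t\sinh h_j(x)+\sinh t\cosh h_j(x)\langle\dot x_0,\nabla h_j\rangle .$$
The inner product has mean zero and variance $1/n$.

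Now build $\omega_{40}$ using only the other walls. Its value at $x$ is at most $\varepsilon$. A ray coming within $0.3$ of one of these walls then spends time at least $0.1$ in $\{\omega_{40}\ge1\}$. Since $A_t\omega\le e^t\omega$, this happens before time $4$ with probability at most $C\varepsilon$. ∎

## 3. Barycentres and the defect

The barycentre of an atomless probability measure $\mu$ on $S$ is the unique point $z$ with $\int v_z\,d\mu=0$. The next two lemmas are versions of the estimate of [BCG], with control of the dimension.

**Lemma 3.** *Consider a family of atomless probability measures, locally Lipschitz in total variation, with parameter in $\mathbb R^k$, where $n-2\le k\le n$. Suppose that at some parameter $d\int\varphi\,d\mu=\mathbb E[\varphi(\xi)\alpha]$, where $\xi$ has law $\mu$ and $\alpha$ is a random covector. Put $I=\mathbb E[\alpha\otimes\alpha]$.*

*Then the $k$-Jacobian of the barycentre is at most $Cn^{-k/2}\sqrt{\det I}$. For $k=n$ it is at most $(\sqrt n/m)^n\sqrt{\det I}$.*

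*Proof.* Put $w=v_z(\xi)$ and $Q=\mathbb E[w\otimes w]$. Let $q_1\ge q_2\ge\cdots$ be the eigenvalues of $Q$; their sum is $1$. By (1) and Cauchy–Schwarz,
$$(1-Q)\,dz=\mathbb E[w\otimes\alpha]=Q^{1/2}KI^{1/2},\qquad\|K\|\le1 .$$
It suffices to bound $\Pi=\prod_{i\le k}\sqrt{q_i}/(1-q_i)$.

If $q_1=1-s>\frac12$, then
$$\Pi\le\frac2s\Big(\frac s{k-1}\Big)^{(k-1)/2}\le\tfrac12n^{-k/2}.$$
If $q_1\le\frac12$, then $\Pi\le4k^{-k/2}$. For the sharp bound in this case, put $t_i=nq_i$ and $z_i=(t_i-1)/m$. Then $\sum z_i=0$ and $|z_i|\le\frac12$, so
$$-\sum\log(1-z_i)\le\sum z_i^2\le\tfrac14\sum(\sqrt{t_i}-1)^2\le-\tfrac14\sum\log t_i .$$
That is,
$$(m/n)^n/\det(1-Q)\le\det(nQ)^{-1/4}.\tag{4}$$
For $k=n$ we get $\Pi\le(\sqrt n/m)^n\det(nQ)^{1/4}\le(\sqrt n/m)^n$. ∎

A *kernel* is a measurable equivariant map $\phi:S\to\operatorname{Prob}(S')$, defined almost everywhere, such that $\int\phi\,d\nu_x$ is atomless. Kernels exist: take $\phi(\xi)=\nu_{\Phi(\bar\xi)}$ for any equivariant map $\Phi:W\to H'$.

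Let $F(x)$ be the barycentre of $\int\phi\,d\nu_x$. Then $F:H\to H'$ is smooth and equivariant. Sampling $\xi\sim\nu_x$ and then $\eta\sim\phi(\xi)$, define the *defect* and its two integrals:
$$\mathfrak e(x)=\inf_{g\in G}\mathbb E\,f_x(\xi,g^{-1}\eta),\qquad \mathcal D(\phi)=\int_{W^+}\mathfrak e,\qquad \mathcal S(\phi)=\int_{W^+\cap\{r\le30\}}\mathfrak e .$$
By (1),
$$\mathfrak e(x')\le e^{(n+1)d(x,x')}\mathfrak e(x).\tag{5}$$
In particular $\int_M\mathfrak e\le n^C\mathcal S$. Call $x$ *$k$-good* if $\mathfrak e(x)<\tau^k$. By (5), points within $R$ of a $(k+1)$-good point are $k$-good.

**Lemma 4.** *We have $\mathfrak e\le1$, $\;|\operatorname{Jac}F|\le1-\mathfrak e/2$, and $\|\Lambda^kdF\|\le C$ for $k\ge n-2$.*

*Proof.* Lemma 3 applies with $\alpha=mv_x(\xi)$ and $I=m^2/n$. This gives the last claim.

Let $B=\mathbb E[v_{F(x)}(\eta)\otimes v_x(\xi)]$. Choose $g$ with $gx=F(x)$ whose derivative is an orthogonal polar factor of $B$. This shows that $\mathfrak e\le1-\|B\|_1$, where $\|\cdot\|_1$ is the trace norm.

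If $q_1>\frac12$, then $|\operatorname{Jac}F|\le\frac12$. Otherwise $|\det nB|\le\det(nQ)^{1/2}$ and (4) give
$$|\operatorname{Jac}F|=|\det nB|\frac{(m/n)^n}{\det(1-Q)}\le|\det nB|^{1/2}\le\|B\|_1^{n/2}\le1-\mathfrak e.\qquad∎$$

For $a\in\mathfrak{so}(n,1)$, let $|a|_x$ be its Hilbert–Schmidt norm in a Lorentz frame at $x$. Then $|a|_{x'}\le e^{d(x,x')}|a|_x$. For a $G$-valued map $u$, put $|du|(x)=\sup_{|w|=1}|u^{-1}du(w)|_x$. Such a map is *equivariant* if $u(\gamma x)=\rho(\gamma)u(x)\gamma^{-1}$.

**Lemma 5.** *On the $1$-good set there is a smooth equivariant map $g$ with $g(x)x=F(x)$ such that, for $v=v_x(\xi)$ and $v'=v_x(g(x)^{-1}\eta)$,*
$$\mathbb E v'=0,\qquad\mathbb E[v\wedge v']=0,\qquad \mathbb Ef+|dg|^2\le n^C\mathfrak e .$$

*Proof.* We solve $\Psi(x,g):=\mathbb E(v'-v,\;v\wedge v')=0$. For the identity kernel, $\Psi(x,1)=0$, and $\partial_g\Psi$ multiplies translations by $-m/n$ and rotations by $2/n$. For every kernel, the second derivatives in $g$ near $1$ are at most $n^C$.

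Given $s\in(\mathfrak e(x),\tau)$, compose $\phi$ with an isometry so that $\mathbb Ef_x(\xi,\eta)<s$. At $g=1$, both $\Psi$ and $\partial_g\Psi$ are then within $n^C\sqrt s$ of their values for the identity kernel. The inverse function theorem gives a zero within $n^C\sqrt s$ of $1$.

This zero is characterized by two conditions: $gx=F(x)$, and $\mathbb E[v'\otimes v]$ is symmetric positive definite. It is therefore independent of the choices, equivariant and smooth. Finally, (1) gives $|\partial_x\Psi|\le n^C\sqrt{\mathbb Ef}$, which bounds $dg$. ∎

We use the following consequence repeatedly. Along a $1$-good path of length at most $C\log n$ starting at $x$, the element $g(x)^{-1}g(\cdot)$ is negligibly close to $1$, and $g(x)^{-1}F$ is negligibly $C^1$-close to the identity. In particular, $F$ embeds the $R$-ball about a $2$-good point almost isometrically.

The two main estimates are the following.

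**Proposition A.** *For every kernel $\phi$ there is a kernel $\phi'$ with $\mathcal S(\phi')\le\varepsilon\mathcal D(\phi)$.*

**Proposition B.** *Every kernel satisfies $\mathcal D(\phi)\lesssim\mathcal S(\phi)$.*

**Proof of Theorem 1.** For $n\ge n_0$, the propositions give $\mathcal D(\phi')\le\frac12\mathcal D(\phi)$. Iterating produces kernels $\phi_k$ with $\mathcal D(\phi_k)\to0$.

By (5) and compactness of $W/\Gamma$, their defects tend to zero uniformly on $W$. Hence $g_k$ is eventually defined on all of $W$, and $|dg_k|\to0$. For $o\in W$ and $\gamma\in\Gamma$, it follows that
$$g_k(o)^{-1}\rho(\gamma)g_k(o)\longrightarrow\gamma .$$

Suppose the points $g_k(o)o$ had a limit point at infinity. Then $\rho(\Gamma)$ would fix it and, being discrete, would be virtually abelian. This is false. So a subsequence of $g_k(o)$ converges, and its limit conjugates $\rho$ to the holonomy. ∎

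## 4. A Poincaré inequality for boundary maps

Let $u$ be an equivariant locally Lipschitz $G$-valued map on a relatively open set $U\subset W^+$. At $x\in U$, we consider a random pair $(\xi,\xi')$ of one of two types.

* **Type I.** Sample $\xi\sim\nu_x$ and $\eta\sim\phi(\xi)$, and set $\xi'=u(x)^{-1}\eta$. Here $\phi$ is a kernel, except that atoms are allowed. Put $\sigma=0$.
* **Type II.** Sample $\eta\sim\nu_{u(x)x}$ and $\xi'\sim\psi(x,\eta)$, and set $\xi=u(x)^{-1}\eta$. Here $\psi(x,\eta)\in\operatorname{Prob}(S)$ is equivariant, and locally Lipschitz in $x$ for total variation, uniformly in $\eta$. Put $\sigma(x)=\mathbb E\operatorname{Lip}_x\psi(\cdot,\eta)$, using the pointwise Lipschitz constant.

In both cases $\xi$ has law $\nu_x$. Write $\bar f=\mathbb Ef$.

Let $\Xi(v,v')$ be a tensor expression that vanishes on the diagonal and has $C^2$-norm at most $n^C$. Differentiating under the integral gives, almost everywhere,
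$$\nabla_w\mathbb E\,\Xi=\mathbb E\big[\nabla^0_w\Xi+m\langle v,w\rangle\Xi\big]+\Lambda(w)+O\big(n^C(|du|\sqrt{\bar f}+\sigma)\big).\tag{6}$$
Here $\nabla^0$ keeps $\xi,\xi'$ fixed, and
$$\Lambda(w)=-\mathbb E\big[\partial_i\Xi(v,v)\cdot(u^{-1}du(w))(v)\big],$$
with $i=2$ for Type I and $i=1$ for Type II. Thus $\Lambda=0$ if $\Xi$ vanishes to second order on the diagonal. In general $\Lambda$ has opposite signs in the two types, because $\partial_1\Xi+\partial_2\Xi=0$ on the diagonal.

At $x\in\partial W^+$, with outward normal $\mathbf n$, call $\xi$ *outgoing* if $\langle v,\mathbf n\rangle>-\delta/2$.

**Lemma 6.** *Let $\chi:W^+\to[0,1]$ be invariant, Lipschitz and supported in $U$. Put $\mathcal R=|\nabla\chi|+\chi(|du|^2+\sigma)$. For every weight $\omega$ of Lemma 1,*
$$\int_{W^+}\omega\chi\bar f\le n^C\int_{W^+}\omega\mathcal R+C\int_{\partial W^+}\chi\,\mathbb E[f;\ \xi\text{ outgoing}].$$
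*It suffices that the hypotheses hold locally off a locally finite family of geodesics, provided $\mathcal R$ is integrable.*

*Proof.* Let $V=\mathbb E\big[f\big(v+\frac1m(v-v')\big)\big]$. By (1),
$$\operatorname{div}^0(fv)+mf=f(2-f),\qquad \operatorname{div}^0\big(f(v-v')\big)+mf\langle v,v-v'\rangle=mf^2 .$$
So, up to the error in (6),
$$\operatorname{div}V=2\bar f,\qquad V=\tfrac1m\nabla\bar f-\tfrac2m\mathbb E[fv'].$$
Young's inequality now gives
$$\operatorname{div}(\chi V)\ge\tfrac32\chi\bar f-n^C\mathcal R,\qquad\big|\chi V-\tfrac1m\nabla(\chi\bar f)\big|\le\tfrac3m\chi\bar f+n^C\mathcal R.\tag{7}$$
Multiply the first inequality by $\omega$ and integrate by parts twice:
$$\tfrac32\int\omega\chi\bar f\le\tfrac1m\int\chi\bar f\,(\Delta\omega+3|\nabla\omega|)+n^C\!\int\omega\mathcal R+\int_{\partial W^+}\!\chi\big(\omega\langle V,\mathbf n\rangle-\tfrac1m\bar f\,\partial_{\mathbf n}\omega\big).$$
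By Lemma 1, the first term on the right is absorbed by the left side. The boundary integrand is at most $\omega\chi\,\mathbb E[f(\langle v,\mathbf n\rangle+\delta/2)]$, which proves the inequality.

In the singular case, $\chi\bar f$ and $\chi V$ are bounded and have integrable gradient off a set of codimension at least $2$. They therefore lie in $W^{1,1}$, and the same proof applies. ∎

For outgoing $\xi$ we have $\sinh\delta+\cosh\delta\,\langle v,\mathbf n\rangle\ge\delta/3$. The hyperboloid model then shows that $\xi$ lies in the ball $O_j$ of the adjacent wall, and that $\cosh d(\bar x,\bar\xi)\le4/\delta$.

Let $J=J(x,\xi)\subset M$ be the geodesic of length $\log n$ from $\bar x$ through $\bar\xi$. Its direction is uniformly distributed, and $\cosh^m\delta\lesssim1$. Invariance of Liouville measure on $M$ therefore gives, for $\varphi\ge0$,
$$\int_{\partial W^+}\mathbb E\Big[\int_J\varphi;\ \xi\text{ outgoing}\Big]\lesssim\int_M\varphi.\tag{8}$$

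## 5. Proof of Proposition A

We may assume $\mathcal D=\mathcal D(\phi)>0$. We will transport $g$ from $\{r\ge40\}$ to the boundary.

**A retraction.** Let $\Sigma_j=\{h_j=0.4\}$. If nonempty, the set $\Sigma_j\cap\{h_k<0.4\}$ projects to a round ball $B_{jk}\subset P_j$. Its centre lies on the common perpendicular of $P_j$ and $P_k$, which we call an *axis*. For fixed $j$, these balls have disjoint closures.

Off the axes, define $\pi$ as follows. On $\{r\ge40\}$ it is the identity. If $h_j(x)<0.4$, project $x$ orthogonally to $P_j$. If the result lies in some $B_{jk}$, move it radially to $\partial B_{jk}$. Then lift normally to $\Sigma_j$.

This is well defined. Suppose $h_j(x)$ and $h_k(x)$ are both less than $0.4$. By (2), $h_k$ decreases along the normal from $x$ to $\Sigma_j$. So both rules give the unique point of $\Sigma_j\cap\Sigma_k$ in the half-plane that contains $x$ and is bounded by the axis. Hence $\pi$ is locally Lipschitz off the axes.

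For $x\in W^+$ with $r(x)<40$, choose $j$ minimizing $h_j(x)$. Suppose $x$ projects to distance $s$ from the centre of a ball $B_{jk}$ of radius $s_0>s$. Then
$$|d\pi|\le C\,\frac{\sinh s_0}{\sinh s},\qquad e^{d(x,\pi x)}\le e^{1+s_0-s}\le C\,\frac{\sinh s_0}{\sinh s}.$$
Put $L=C(\sinh s_0/\sinh s)^2$ at such points, and $L=C\ge1$ elsewhere. Then $e^{d(x,\pi x)}|d\pi|\le L$.

We claim that, for $-\delta\le t<0.4$,
$$\int_{\{\min h_j=t\}}L^2\,\mathfrak e\circ\pi\le n^C\Big(\frac{\cosh t}{\cosh0.4}\Big)^m\mathcal D.\tag{9}$$
Use polar coordinates in the balls $B_{jk}$, together with
$$\int_0^{s_0}(\sinh s/\sinh s_0)^{m-5}\,ds\le1 .$$
This bounds the left side of (9) by $C(\cosh t/\cosh0.4)^m$ times the sum of the integrals of $\mathfrak e$ over $\{r=40\}$ and over the spheres $\Sigma_j\cap\Sigma_k$.

The $\Sigma_j$ are convex hypersurfaces, and each sphere is a convex hypersurface of a hyperplane. A ball of radius $1/n$ meets at most two of the $\Sigma_j$. So these sets meet such a ball in measure at most $n^C$ times its volume. Averaging (5) over such balls proves (9).

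Take $\omega=\omega_{30}$. The factor in (9) is exponentially small for $t\le0.31$, and $\omega\le\varepsilon$ beyond that level. Hence
$$\int_{W^+}\omega L^2\,\mathfrak e\circ\pi+\int_ML^2\,\mathfrak e\circ\pi\le\varepsilon\mathcal D.\tag{10}$$

**The new kernel.** Put $u=g\circ\pi$ wherever $\pi(x)$ is $1$-good, and extend $u$ measurably and equivariantly. Let $\phi'(\xi)$ be the point mass at $u(\bar\xi)\xi$.

Apply Lemma 6 to the Type I pairs of $(\phi',u)$, with $\chi=[2-\tau^{-2}\mathfrak e\circ\pi]$. Lemma 5 and (5) give
$$\mathcal R+(1-\chi)\lesssim L^2\,\mathfrak e\circ\pi.$$

For the boundary term, note that $u(x)=u(\bar x)$ on $\partial W^+$. Put $\mathcal I=\int_JL^2\,\mathfrak e\circ\pi$. We claim that $f\lesssim\mathcal I$. This is trivial if $\mathcal I\ge\tau^2$. Otherwise (5) gives $\sup_J\mathfrak e\circ\pi\le(n+2)\mathcal I<\tau$, and so
$$f_x\big(\xi,u(\bar x)^{-1}u(\bar\xi)\xi\big)\le n^C\Big(\int_J|du|\Big)^2\le n^C\mathcal I .$$

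Lemma 6, (8) and (10) now yield
$$\mathcal S(\phi')\le\int_{W^+\cap\{r\le30\}}(\chi\bar f+1-\chi)\le\varepsilon\mathcal D .$$

To remove atoms, replace $\phi'(\xi)$ by $u(\bar\xi)_*\nu_z$, where $z$ lies at distance $t$ along the ray $[\bar\xi,\xi)$. By dominated convergence as $t\to\infty$, the bound survives for large $t$. ∎

## 6. The map $F$ is almost an embedding

In §§6–8, fix a kernel and put $\mathcal E=\mathcal S+\varepsilon\mathcal D$. To prove Proposition B, it suffices to show that $\mathcal D\lesssim\mathcal E$.

Call distinct points of $H$ *partners* if $F$ identifies them. Let $U$ be the set of $2$-good points with $r\ge3$.

**Lemma 7.**

1. *Let $\mathcal X$ consist of the points with $r\ge3$ that either lie outside $U$ or have a partner with $r\ge3$. Then $\operatorname{vol}\mathcal X\lesssim\mathcal D$.*
2. *Let $\mathcal O$ consist of the points of $U\cap\{r\le25\}$ having a partner in that same set. Then $\operatorname{vol}\mathcal O\lesssim\mathcal E$.*

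*Proof.* Let $k(y)=\#(F^{-1}(y)\cap U)$. Since $\rho$ is discrete and faithful, the area formula on the quotients shows that $k$ is integrable.

Choose a random segment from $y\in H'$. A preimage $x\in U$ *survives* if the segment lifts through $F$, starting at $x$, to a $2$-good path ending in $U$. Let $x_t$ be the segment from $x$ that $g(x)$ maps to the chosen one. If $x$ survives, its lift ends negligibly close to $x_4$.

Call $x$ *regular* if $x_t$ is typical and $3$-good throughout. Regular preimages survive. By Lemma 2 and (5), the probability that $x$ is not regular is at most $o(1)+p(x)$, where
$$p=Cn\tau^{-3}\int_0^4A_t(1_W\mathfrak e)\,dt.$$
We have $\int p\lesssim\mathcal D$, and (3) gives $\int_{r\le25}p\lesssim\mathcal E$.

*Partners usually move apart.* Let $x,x'\in U$ be partners at distance $d$. Then $d\ge R$. Let $\alpha,\alpha'$ be the components of $\dot x_0,\dot x'_0$ along $[x,x']$, and put $d'=d(x_4,x_4')$. The hyperboloid model gives
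$$\cosh d'-1\ge(\cosh^24-|\alpha\alpha'|\sinh^24)(\cosh d-1)-C(|\alpha|+|\alpha'|)\sinh d .$$
With probability $1-o(1)$, we have $|\alpha|,|\alpha'|\le n^{-9/20}=o(R)$. In that case $d'\ge d+1/n$.

*Reversibility.* Let $k'$ be the number of survivors. Let $j$ be the number of ordered pairs of distinct survivors whose lifts end no farther apart than they began, divided by $\max(k',1)$.

Reversing segments preserves Liouville measure and matches the survivors bijectively. Every pair is counted for the segment or for its reverse. Hence
$$\int\mathbb E(k'-1)_+\le2\int\mathbb Ej .$$
If $k'<k/2$, then $j\le k-k'$. If $k'\ge k/2$, we use the previous paragraph. Together these give $\mathbb Ej\le\mathbb E(k-k')+o(1)k$. Therefore
$$\int_{k\ge2}(k-1)\le\int_{k\ge2}\big(3\,\mathbb E(k-k')+o(1)k\big)\le o(1)\int_{k\ge2}k+3\int p .$$
It follows that $\int_{k\ge2}k\lesssim\mathcal D$.

The set $\{r\ge3\}\setminus U$ has volume $\lesssim\mathcal D$, and so does its image, since $|\operatorname{Jac}F|\le1$. Also $|\operatorname{Jac}F|\ge\frac12$ on $U$. This proves part 1.

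For part 2, let $k_1(y)$ count the preimages in $U\cap\{r\le25\}$. If at least two of them are regular, then every regular one has $x_4\in\mathcal X\cap\{r\ge30\}$. Thus $k_1-1$ is at most the number of preimages that are not regular or have $x_4$ in that set. Averaging and using (3) gives
$$\int_{k_1\ge2}k_1\le C\int_{r\le25}\big(p+A_41_{\mathcal X\cap\{r\ge30\}}\big)\lesssim\mathcal E.\qquad∎$$

**Exceptional sets.** Let $\mathcal B_0$ be the closure of the set of $x\in W\cap\{r\le24\}$ such that either

* $x$ is not $3$-good, or
* $r(x)\ge4$ and $x$ has a $3$-good partner with $4\le r\le24$.

For any fixed $C$, a point within $C\ell$ of $\mathcal B_0$ is either not $4$-good or lies in $\mathcal O$, because $\ell=o(R)$. So this neighbourhood has volume $\lesssim\mathcal E$.

Enlarge $\mathcal B_0$ to a closed set $\mathcal B$ by adding the points with $6\le r\le18$ from which at least half of all segments meet $\mathcal B_0$. From any point within $20\ell$ of an added point, half of all segments spend time at least $\ell$ within $C\ell$ of $\mathcal B_0$. By invariance of Liouville measure, such points also have volume $\lesssim\mathcal E$.

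Put $b(x)=\min\big(20,\,d(\bar x,\mathcal B)/\ell\big)$. Points of $M$ with $b<20$ are not $4$-good. Hence
$$\operatorname{vol}(W^+\cap\{b<20\})+\operatorname{area}(M\cap\{b<20\})\lesssim\mathcal E.\tag{11}$$

The map $F$ embeds $\mathcal C=\{4<r<24\}\setminus\mathcal B_0$. Define
$$\zeta=[r-14],\qquad N(y)=\sum_{F(x)=y}\zeta(x)\operatorname{sgn}\operatorname{Jac}F(x),$$
and, on $\mathcal C$, the excess degree
$$a=N\circ F-\zeta\operatorname{sgn}\operatorname{Jac}F.$$

For $m$-forms $\theta$, Stokes' theorem gives $\int N\,d\theta=-\int d\zeta\wedge F^*\theta$. So $N$ has bounded variation. Write $DN=\mu_0+\mu_1$, where $\mu_0$ is the contribution of $\mathcal B_0$ to the right side and $\mu_1$ is the contribution of $\mathcal C$. On $F(\mathcal C)$, the measure $\mu_1$ is the derivative of $(\zeta\operatorname{sgn}\operatorname{Jac}F)\circ F^{-1}$. The bound on $\Lambda^mdF$ therefore gives
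$$\int|\mu_0|+\int_{\mathcal C}|Da|\lesssim\mathcal E.\tag{12}$$

**Lemma 8.** $\displaystyle\int_{\{6\le r\le18,\ b>0\}}|a|\lesssim\mathcal E$.

*Proof.* The value $|a(x)|$ is at most the number of partners of $x$ in $\mathcal X$. Hence $\int_{\mathcal C}|a|\le2\operatorname{vol}\mathcal X\lesssim\mathcal D$.

Put $a_1=[21-r]\,a$ on $\{r>4\}\setminus\mathcal B_0$, with $a_1=0$ for $r\ge21$. From a point in the domain of integration, at least a third of all segments are typical and avoid $\mathcal B_0$. These stay in the domain of $a_1$ and end where $a_1=0$.

Integrating the variation of $a_1$ along these segments, and using (3), bounds the required integral by
$$3\int_0^4\!\int_{r\le18}A_t|Da_1|\,dt\le C\int_{\mathcal C}|Da|+\varepsilon\int_{\mathcal C}|a|\lesssim\mathcal E.\qquad∎$$

## 7. An approximate inverse of $F$

### Attaching model ends

Wherever $\bar x$ is $1$-good, put $u(x)=g(\bar x)$ and $\hat F(x)=u(x)x$. On $W$ we have $\hat F=F$. At height $h$ outside $W$,
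$$|du|(x)\le\frac{e^h}{\cosh h}\,|dg|(\bar x)\le2|dg|(\bar x).$$
So $\hat F$ is a local homeomorphism whose local bi-Lipschitz constant is negligibly close to $1$.

Let
$$\Sigma=\{r=10,\ b\ge5\},\qquad Y_1=H'\setminus F(\Sigma),\qquad Y_2=\{x\in H:r<11,\ b>5\}.$$
Form $Y$ by gluing $x\in Y_2$ to $F(x)\in Y_1$ whenever $r(x)>10$. The gluing map is an open embedding. Its graph is closed because $F(\Sigma)$ has been removed. Hence $Y$ is a Hausdorff manifold.

The inclusion of $Y_1$ and the map $\hat F$ on $Y_2$ define a local homeomorphism $Y\to H'$. Give $Y$ the pulled-back hyperbolic metric, which may be incomplete. There is an open embedding
$$\iota:\{r<24,\ b>5\}\to Y,$$
equal to $x\in Y_2$ for $r<11$ and to $F(x)\in Y_1$ for $r>10$.

Let $\varrho(y)$ be the supremum of the radii on which $\exp_y$ is defined. Put $\kappa=[2-\varrho/\ell]$, an $\ell^{-1}$-Lipschitz function on $Y$. Define
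$$\mathcal K'=F(\{9\le r\le11,\ b\ge1\})\subset H',\qquad \mathcal K=\big(Y_2\cup(Y_1\cap\mathcal K')\big)\setminus\iota(\{r<24,\ b>10\}).$$

Then $\varrho\ge3\ell$ off $\mathcal K$. Indeed, a point of $Y_1$ within $3\ell$ of $F(\Sigma)$ is the image of a point within $4\ell$ of $\Sigma$. Such a point, or a point of $Y_2\setminus Y_1$, can avoid $\mathcal K$ only if it lies in $Y_2$ with $r<10.5$ and $b>10$. It then has a $3\ell$-ball in $Y_2$.

### Labelling rays

For $y\in Y$ and $\eta\in S'$, the *trajectory* $y_t$ is the maximal geodesic from $y$ that develops onto the ray towards $\eta$. Let $T(y,\eta)\in[0,\infty]$ be its hitting time of $\mathcal K$. Put
$$\kappa^*(y,\eta)=\sup_t\kappa(y_t),\qquad\sigma^*(y)=\int e^{-T(y,\eta)}d\nu_y(\eta).$$

If $\kappa^*<1$, the trajectory is complete and has $\varrho>\ell$ throughout. Rays towards $\eta$ do not diverge, so $\kappa^*(\cdot,\eta)$ is $\ell^{-1}$-Lipschitz. Moreover,
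$$\operatorname{Lip}_{y'}\kappa^*(\cdot,\eta)\le C\ell^{-1}e^{-T(y,\eta)}\qquad\text{if }d(y,y')\le2/n.\tag{13}$$
To see this when $T>0$, note that $\kappa$ vanishes until time $T$ on all trajectories starting near $y'$. Once synchronized on horospheres, these trajectories have contracted by $e^{-T}$ by that time.

A discrete subgroup of $G$ acts amenably on $S'$. Hence there is a measurable, almost everywhere equivariant map from $S'$ to the probability measures on any compact metric space on which the subgroup acts [Zi, 4.3.7 and 4.3.9]. Fix such a map $\psi_0:S'\to\operatorname{Prob}(S)$.

We may assume that $\int\psi_0\,d\nu_y$ is atomless. Its atoms form a countable invariant set $Z$. Their stabilizers are trivial or cyclic, and through $\rho$ they act properly on $S'$ minus at most two points. So $Z\times S'$ has a measurable fundamental domain modulo null sets, and there is an equivariant measurable map $z:Z\times S'\to H$. Replace each atom $\xi\in Z$ of $\psi_0(\eta)$ by the same multiple of $\nu_{z(\xi,\eta)}$.

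Suppose $\kappa^*(y,\eta)<1$. If the trajectory eventually stays in $Y_2$ and converges there to a point $\xi'\in\bigcup O_j$, let its *label* $\lambda(y,\eta)$ be the point mass at $\xi'$. Otherwise put $\lambda(y,\eta)=\psi_0(\eta)$.

Nearby trajectories are asymptotic, so $\lambda$ is locally constant in $y$. In the first case $\eta=g(\bar\xi')\xi'$, so distinct $\eta$ give distinct $\xi'$.

For $s\in[0,1]$, define
$$\psi(y,s,\eta)=\cos^2\vartheta\;\lambda(y,\eta)+\sin^2\vartheta\;\psi_0(\eta),\qquad\vartheta=\tfrac\pi2\max\big(s,\kappa^*(y,\eta)\big).$$
This is Lipschitz in $(y,s)$ for total variation. The measure $\int\psi\,d\nu_y(\eta)$ is atomless; let $B(y,s)\in H$ be its barycentre. When $s=1$, everything depends only on the image of $y$ in $H'$, and makes sense at every point of $H'$.

Let $y$ and $s$ be locally Lipschitz functions of a parameter in $\mathbb R^k$, with $k\in\{m,n\}$. In Lemma 3, take $\alpha=m\langle v_y(\eta),dy\rangle$ plus either $-2\tan\vartheta\,d\vartheta$ or $2\cot\vartheta\,d\vartheta$, according to which summand of $\psi$ is sampled. The added term has conditional mean zero, so
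$$I=\frac{m^2}n|dy|^2+4\int d\vartheta^2\,d\nu_y .$$
The last form has trace at most $C\ell^{-2}=Cn$ relative to $|dy|^2+ds^2$. Where $s=0$, its trace is at most $Cn\sigma^*$ by (13). Lemma 3 and the arithmetic–geometric mean inequality give, almost everywhere,
$$\operatorname{Jac}_kB(y,s)\le C\operatorname{Jac}_k(y,s),\qquad |\operatorname{Jac}B(y,0)|\le(1+C\sigma^*(y))\,|\operatorname{Jac}y|.\tag{14}$$

### The maps $F'$ and $\Theta$

On $H'$, put $\kappa_1=[2-d(\cdot,F(\Sigma))/\ell]$. Its support lies in the interior of $\mathcal K'$. The map $F'(y)=B(y,\kappa_1(y))$ is locally Lipschitz on all of $H'$, and
$$|\operatorname{Jac}F'|\le1+n^C(\sigma^*+1_{\mathcal K'}).\tag{15}$$

For $x\in W^+$, put
$$(y(x),s(x))=\begin{cases}\big(\iota(x),\ [12-b]\big),&r\le13,\\ \big(F(x),\ \max\{[12-b][14-r],\,\kappa_1(F(x))\}\big),&r\ge13.\end{cases}$$
Wherever $y(x)$ is not defined as a point of $Y$, we have $s=1$ nearby, and we use $F(x)\in H'$ instead. The two rules agree at $r=13$, because $F$ is injective on $\mathcal C$.

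Write $\psi(x,\eta)=\psi(y(x),s(x),\eta)$, and define
$$\Theta:W\to H,\qquad\Theta(x)=B(y(x),s(x)).$$
This map is Lipschitz and commutes with $\Gamma$. It equals $F'\circ F$ on $\{r\ge14\}$.

Almost everywhere, $ds$ is either bounded by $C\ell^{-1}$ or is the pullback by $F$ of a covector so bounded. So the $k$-Jacobian of $(y,s)$ is at most $n^C(\|\Lambda^kdF\|+\|\Lambda^{k-1}dF\|)$. By (14) and Lemma 4,
$$|\operatorname{Jac}\Theta|\le n^C,\qquad \operatorname{Jac}_m(\Theta|_M)\le n^C,\qquad|\operatorname{Jac}\Theta|\le1+C\sigma^*\!\circ\iota\ \text{ on }\{r\le15,\ b>12\}.\tag{16}$$

### Bounding the errors

**Lemma 9.** *Let $\xi$ be outgoing at $x\in\partial W^+$, and suppose $b\ge12$ on $J(x,\xi)$. Then the trajectory from $\iota(x)$ towards $u(x)\xi$ never meets $\mathcal K$. Its label is a point $\xi'$ with $f_x(\xi,\xi')\le n^C\int_J\mathfrak e$.*

*Proof.* Use the Klein model centred at $\bar x$. On the outer half-ball, $z\mapsto\bar z$ is Euclidean orthogonal projection. Consider the points of the closed outer half-ball that project within hyperbolic distance $1/n$ of $J$. They contain a relative Euclidean $n^{-C}$-neighbourhood of the chord $[x,\xi]$.

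On this set, the map $u(x)^{-1}\hat F$ is $z\mapsto g(\bar x)^{-1}g(\bar z)z$. It preserves the sphere at infinity. In Lipschitz norm it differs from the identity by at most $n^C\max_J\sqrt{\mathfrak e}$, which is negligible.

The chord therefore lifts within this set, which is disjoint from $\mathcal K$. The lift ends on the sphere within $n^C\max_J\sqrt{\mathfrak e}$ of $\xi$. Finally, $\max_J\mathfrak e\le n^C\int_J\mathfrak e$ by (5). ∎

**Lemma 10.**
$$\int_{H'}|N|\,(\sigma^*+1_{\mathcal K'})+\int_{W^+\cap\{r\le15,\ b\ge12\}}\sigma^*\circ\iota\ \lesssim\ \mathcal E .$$

*Proof.* The term containing $1_{\mathcal K'}$ is bounded by Lemma 8, since $\zeta=0$ for $r\le11$.

Transport $w_0=[b-11][16-r]$ to $Y$ by $\iota$. Transport $w_1=[4b-1][r-7][16-r]$ to $H'$ by $F|_{\mathcal C}$. Extend both by zero, and put
$$w=w_0+(1-w_1)|N|.$$
The second summand is a function on $Y_1$ vanishing near $\mathcal K'$, and we extend it by zero to $Y_2$. Then $w$ vanishes near $\mathcal K$.

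Let $Y^+=Y_1\cup(Y_2\cap W^+)$. We claim that $\int_{Y^+}|Dw|\lesssim\mathcal E$. Write
$$Dw=(Dw_0-|N|\,Dw_1)+(1-w_1)D|N|.$$

* The last term has mass at most $\int|\mu_0|+C\operatorname{vol}(W\cap\{b<1\})$.
* Where $b<13$, we use $|Dw_0|\le C\ell^{-1}$ and $|N||Dw_1|\le C\ell^{-1}(1+|a|)$.
* Elsewhere the bracket is supported in two layers. On $7\le r\le8$ we have $|N|=|a|$. On $15\le r\le16$ we have $w_0=w_1$ and $\big|1-|N|\big|\le|a|$.

The claim follows from (11), (12) and Lemma 8.

For $y\in Y^+$, let $T_1$ be the smaller of $T(y,\eta)$ and the exit time from $Y^+$. Along almost every trajectory,
$$w(y)e^{-T}\le\int_0^{T_1}e^{-t}\,|dw(y_t)|+e^{-T_1}1_{\{T_1<T<\infty\}}.$$
Integrate against Liouville measure. The first term contributes at most $\int_{Y^+}|Dw|$. The second contributes at most the flux through $\partial W^+$ of trajectories that later meet $\mathcal K$.

At an exit point $x$, the velocity is negligibly close to $v_x(\xi)$, where $\xi=u(x)^{-1}\eta$. So $\xi$ is outgoing. If the trajectory later meets $\mathcal K$, Lemma 9 implies $\int_J1_{\{b<20\}}\ge\ell$. By (8) and (11), this flux is $\lesssim\mathcal E$. Hence $\int_{Y^+}w\sigma^*\lesssim\mathcal E$.

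Finally, $w\ge1$ on $\iota(\{r\le15,\ b\ge12\})$, and $|N|\le w+(w_1|N|-w_0)_+$ on $Y_1$. The last term vanishes unless $w_1>0$, and there it is at most $|a|+1_{\{b<12\}}$. Its integral is therefore $\lesssim\mathcal E$. ∎

## 8. Proof of Proposition B

**Step 1: the approximate inverse is accurate on $M$.** Apply Lemma 6 to the Type II pairs given by $u$ and $\psi(x,\eta)$, with
$$\omega=\omega_1,\qquad\chi=[2-\tau^{-2}\mathfrak e(\bar x)]\,[b-13].$$
We have $|\nabla\chi|+\chi|du|^2\lesssim\mathfrak e(\bar x)+1_{\{b<20\}}$.

By (13) and Lemma 10, $\int_{r\le15}\chi\sigma\lesssim\mathcal E$. For $r>15$ we have $\chi\sigma\le n^C(\sigma^*+1_{\mathcal K'})\circ F$, and $|N\circ F|=1$ off $\mathcal X$. So Lemmas 7 and 10 give $\int_{r>15}\chi\sigma\lesssim\mathcal D$. Since $\omega\le\varepsilon$ there, we conclude that $\int\omega\mathcal R\lesssim\mathcal E$.

On $\partial W^+$, Lemma 9 gives $f\lesssim\int_J(\mathfrak e+1_{\{b<20\}})$ for outgoing $\xi$. By (8) and (11), the boundary term is also $\lesssim\mathcal E$. Thus $\int\omega\chi\bar f\lesssim\mathcal E$.

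Now average along outward normals to $M$ of length $1/n$. Use the gradient bound in (7) for $\chi\bar f$, and use (13) for $\sigma$. On $M$ we have $\chi=[b-13]$, and we obtain
$$\int_M\Big(\chi(\bar f+\sigma)+\mathfrak e+(1-\chi)+|\nabla^M\chi|\Big)\lesssim\mathcal E.\tag{17}$$

**Step 2: the mean normal displacement is of second order.** Let $\mathbf n$ be the outward normal of $M$. Write $v=v^\top+\alpha\mathbf n$ and $v'=v'^\top+\alpha'\mathbf n$, and put
$$\Xi=\alpha v'^\top-\alpha'v^\top.$$
By (1), $\nabla^M\alpha=\alpha v^\top$ and $\operatorname{div}_Mv^\top=-(m-1)-\alpha^2$. Also $\langle v^\top,v'^\top\rangle=1-f-\alpha\alpha'$. Substituting gives
$$\operatorname{div}^0_M\Xi+m\langle v,\Xi\rangle=2(\alpha-\alpha')-f\,(n\alpha-\alpha').$$
Applying (6) along $M$, for either type,
$$\operatorname{div}_M\mathbb E\,\Xi=2\,\mathbb E(\alpha-\alpha')+\operatorname{tr}_M\Lambda+O\big(n^C(\bar f+\mathfrak e+\sigma)\big).$$

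For the Type I pairs of $(\phi,g)$, Lemma 5 gives $\mathbb E\,\Xi=0$, $\;\mathbb E(\alpha-\alpha')=0$ and $\bar f\le n^C\mathfrak e$. Hence $\operatorname{tr}_M\Lambda=O(n^C\mathfrak e)$.

For our Type II pairs, $\Lambda$ only changes sign, so the same bound holds. Multiply the identity for these pairs by $\chi$ and integrate over the closed manifold $M/\Gamma$. By (17),
$$\Big|\int_M\chi\,\mathbb E(\alpha'-\alpha)\Big|\lesssim\mathcal E.\tag{18}$$

**Step 3: $\Theta$ has almost full volume.** Let $p_j$ be the projection to $P_j$, and put
$$\beta=\Big(\int_0^{-h_j}\cosh^mt\,dt\Big)\,p_j^*\mathrm{vol}_{P_j}.$$
This is a primitive of the volume form. It has norm at most $1$ and is invariant under the stabilizer of $P_j$. Use this primitive on each wall. Stokes' theorem for the geodesic homotopy from the identity to $\Theta$ gives
$$\int_W\operatorname{Jac}\Theta-\operatorname{vol}W=\int_M\Theta^*\beta.\tag{19}$$

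We claim that, almost everywhere on $M\cap\{\chi>0\}$,
$$\Big|\frac{\Theta^*\beta}{\mathrm{vol}_M}-\frac nm\,\mathbb E(\alpha'-\alpha)\Big|\lesssim\bar f+\mathfrak e+\sigma.\tag{20}$$
If the right side is at least $\tau$, this follows from (16).

Otherwise, $z=\Theta(x)$ solves $\mathbb E\,v_z(\xi')=0$. The comparison function $z\mapsto\mathbb E\,v_z(\xi)$ vanishes at $x$ and has derivative $-m/n$ there. The inverse function theorem gives
$$\exp_x^{-1}\Theta(x)=\tfrac nm\,\mathbb E(v'-v)+O(n^C\bar f).$$
Differentiating the equation for $\Theta$ along $M$ gives
$$\big(1-\mathbb E[v_z(\xi')\otimes v_z(\xi')]\big)\,d\Theta=m\,\mathbb E[v_z(\xi')\otimes v]+O\big(n^C(|du|+\sigma)\big).$$
So $d\Theta$ differs from parallel transport by $O\big(n^C(\sqrt{\bar f}+\sqrt{\mathfrak e}+\sigma)\big)$. The displacement of $x$ is $O(n^C\sqrt{\bar f})$. Substituting into $\beta$ proves (20).

Combining (16)–(20), we obtain
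$$\operatorname{vol}W-\int_W\operatorname{Jac}\Theta\lesssim\mathcal E.\tag{21}$$

**Step 4: conclusion.** Let $K=e^{Cn^{3/5}}$. By (16), (11) and Lemma 10,
$$\int_W(1-\zeta)\operatorname{Jac}\Theta\le\int_W(1-\zeta)+K\mathcal E .$$
Where $\zeta>0$, we have $\Theta=F'\circ F$. The area formula, (15), Lemma 10 and Lemma 4 give
$$\int_W\zeta\operatorname{Jac}\Theta=\int_{H'}N\operatorname{Jac}F'\le\int_{H'}|N|+K\mathcal E\le\int_W\zeta\,(1-\mathfrak e/2)+K\mathcal E .$$
Adding these two inequalities and comparing with (21) shows that $\int_W\zeta\mathfrak e\lesssim\mathcal E$. Therefore
$$\mathcal D\le\mathcal S+\int_W\zeta\mathfrak e\lesssim\mathcal S+\varepsilon\mathcal D .$$
The last term is absorbed for large $n$. This proves Proposition B and completes the proof of Theorem 1. ∎

## 9. Proof of Theorem 2

Here $W$ and $M$ again denote the manifold and its boundary. We use the vanishing theorem of Calabi–Weil and Garland–Raghunathan [We, GR]: a complete finite-volume hyperbolic $k$-manifold $V$ without boundary has $H^1(V;\mathfrak{so}(k,1))=0$ when $k\ge4$.

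The double $DW=W\cup_M\overline W$ is such a manifold. Let $\mathsf r$ be its reflection. The fixed set $M$ meets each cusp of $DW$ in finitely many cusps of its own. So $M$ has finitely many components, each complete and of finite volume.

Let $E$ be the local system of Killing fields on $DW$; the reflection acts on it. Along $M$ we have $E=E_+\oplus E_-$, with fibres $\mathfrak{so}(n-1,1)$ and $\mathbb R^{n-1,1}$. The reflection acts by $\pm1$ on $E_\pm$.

Suppose the restriction of $\theta\in H^1(W;E)$ lies in $H^1(M;E_\pm)$. Then $\theta$ and $\pm\mathsf r_*\theta\in H^1(\overline W;E)$ agree on $M$. By Mayer–Vietoris, $\theta$ is the restriction of a class in $H^1(DW;E)=0$. Hence $\theta=0$.

This proves the assertion for $n=4$. If $n\ge5$, the vanishing theorem also gives $H^1(M;E_+)=0$. Every class then restricts into $H^1(M;E_-)$, and so vanishes. ∎

## References

[AS] T. Aougab and P. Storm, *Infinitesimal rigidity of a compact hyperbolic 4-orbifold with totally geodesic boundary*, arXiv:0809.3568.

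[BCG] G. Besson, G. Courtois and S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BKM] M. Bonk, B. Kleiner and S. Merenkov, *Rigidity of Schottky sets*, Amer. J. Math. 131 (2009).

[DE] A. Douady and C. Earle, *Conformally natural extension of homeomorphisms of the circle*, Acta Math. 157 (1986).

[Fr] R. Frigerio, *Hyperbolic manifolds with geodesic boundary which are determined by their fundamental group*, Topology Appl. 145 (2004).

[GR] H. Garland and M. S. Raghunathan, *Fundamental domains for lattices in (R-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).

[KS1] S. Kerckhoff and P. Storm, *Local rigidity of hyperbolic manifolds with geodesic boundary*, arXiv:0906.2472.

[KS2] S. Kerckhoff and P. Storm, *From the hyperbolic 24-cell to the cuboctahedron*, Geom. Topol. 14 (2010).

[Mi] N. Miller, *Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds*, arXiv:2610.23594.

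[St] P. Storm, *Minimal volume Alexandrov spaces*, arXiv:math/0112095; *The barycenter method on singular spaces*, arXiv:math/0301087.

[We] A. Weil, *On discrete subgroups of Lie groups II*, Ann. of Math. 75 (1962).

[Zi] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
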